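\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\osc}{\operatornamewithlimits{osc}}

\begin{document}
\title{A Dimension Estimate for the Boundary Measures of Nonlinear
Parabolic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A non-negative solution to an equation of $p$-laplacian, porous medium, or
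doubly nonlinear type, which vanishes on part of the boundary of an open set
in $\rr^{N+1}$, generates a measure there. We show that this measure is carried
by a set of Hausdorff dimension at most $N+1-\eps$, with $\eps>0$ determined by
the structure of the equation. The open set is arbitrary and the coefficients
are merely measurable. The linear case gives Bourgain's theorem for parabolic
measure, a problem left open by Badger and Genschaw.
\end{abstract}

\section{Introduction}
Fix $N\ge1$ and two open sets $\Omega\subset G\subset\rr^{N+1}$, and let
\[
\Sigma=G\cap\partial\Omega
\]
be the part of the boundary of $\Omega$ that lies in $G$. Points are written
$z=(x,t)$, and $D$ is the gradient in $x$. For $p>1$ and $q>0$, we study
non-negative solutions to
\begin{equation}\label{Eq:main}
\partial_tu^q-\dvg\A(x,t,u,Du)=0\quad\text{in }\Omega .
\end{equation}
Here $\A:G\times\rr\times\rr^N\to\rr^N$ is a Borel function such that
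\begin{equation}\label{Eq:structure}
\A(x,t,u,\xi)\cdot\xi\ge C_o|\xi|^p,\qquad
|\A(x,t,u,\xi)|\le C_1|\xi|^{p-1}
\end{equation}
for two constants $0<C_o\le C_1$. We call $\kappa=C_1/C_o$ the ellipticity
ratio. The choice $q=1$ gives the equations of $p$-laplacian type, $p=2$ those
of porous medium and fast diffusion type, and $q=p-1$ those of Trudinger type.

Let $V(G)$ be the class of non-negative, locally bounded functions $u$ in $G$
with $Du\in L^p_{\rm loc}(G)$. Each $u\in V(G)$ defines a distribution
\begin{equation}\label{Eq:mu}
\langle\mu,\vp\rangle=\iint_G\big[u^q\vp_t-\A(x,t,u,Du)\cdot D\vp\big]\,dxdt,
\qquad\vp\in C_o^\infty(G).
\end{equation}
We say that $u$ is a {\it solution} in $G$ if $\mu=0$, and a {\it sub-solution}
if $\mu\ge0$, in which case $\mu$ is a Radon measure. Continuity in time is not
part of the definition.

Now let $u\in V(\Omega)$ be a solution in $\Omega$, and extend it by zero to
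$G$. We say that {\it $u$ vanishes on $\Sigma$} if at least one of the following
conditions holds.
\begin{itemize}
\item {\bf (B1)} (continuously): $u(z)\to0$ as $z$ tends to any point of
$\Sigma$.
\item {\bf (B2)} (in the sense of Sobolev): $G=O\times(t_1,t_2)$ and
$\Omega=E\times(t_1,t_2)$ for open sets $E\subset O\subset\rr^N$, $u$ is locally
bounded in $G$, and $\psi u\in L^p_{\rm loc}\big(t_1,t_2;W_o^{1,p}(E)\big)$ for
all $\psi\in C_o^\infty(O)$.
\item {\bf (B3)} (in the sense of Wiener): $u$ is a sub-solution in $G$, and
there are locally equi-bounded sub-solutions $u_m$ in $G$, each tending to zero
at every point of $\Sigma$, such that $u_m^q\to u^q$ weakly in
$L^1_{\rm loc}(G)$.
\end{itemize}
The last two conditions allow for irregular boundary points; {\bf (B3)} is
modelled on the construction of Green's function by exhaustion. In all three
cases $u$ is a sub-solution in $G$ (see Lemma~\ref{Lm:ext}), so that $\mu$ is a
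Radon measure supported in $\Sigma$. We call it the {\it boundary measure} of
$u$. It records where and when mass leaves $\Omega$.

Nothing is assumed about $\Sigma$, which may well have positive Lebesgue
measure. Our main result is that $\mu$ nevertheless lives on a set of lower
dimension. We write $\HH^s$ for the Euclidean Hausdorff measure.

\begin{theorem}\label{Thm:main}
Let $N\ge1$, $p>1$ and $q>0$. There exists $c\in(0,\frac12)$, depending only on
$N$, $p$, $q$, such that the following holds with
\begin{equation}\label{Eq:eps}
\eps=\frac{c}{\kappa^N\log(2\kappa)}.
\end{equation}
If $u$ is a solution to \eqref{Eq:main}--\eqref{Eq:structure} that vanishes on
$\Sigma$, and $\mu$ is its boundary measure, then there is a Borel set
$S\subset\Sigma$ with
\[
\mu(G\setminus S)=0\qquad\text{and}\qquad\HH^{N+1-\eps}(S)=0 .
\]
\end{theorem}

Consider in particular a linear operator
$L=\partial_t-\dvg(\mathbf a(x,t)D)$ in $\rr^{N+1}$, where the matrix
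$\mathbf a$ is measurable, possibly non-symmetric, and satisfies
$\mathbf a\xi\cdot\xi\ge C_o|\xi|^2$ and $|\mathbf a\xi|\le C_1|\xi|$. The
{\it parabolic measure} $\omega_\Omega$ of a bounded open set $\Omega$, with
pole $z_o\in\Omega$, is the measure on $\partial\Omega$ that represents the
value at $z_o$ of the Perron--Wiener solution to the Dirichlet problem for $L$.

\begin{corollary}\label{Cor:linear}
Let $\eps$ be as in \eqref{Eq:eps}, with $p=2$ and $q=1$. For every bounded open
set $\Omega\subset\rr^{N+1}$ and every pole, $\omega_\Omega$ is carried by a set
of zero $\HH^{N+1-\eps}$ measure. In the parabolic metric
$|x-y|+|t-s|^{1/2}$, this set has Hausdorff dimension at most $N+2-\eps$.
\end{corollary}

For $N\ge2$, the dependence of $\eps$ on $\kappa$ cannot be removed, whatever
the exponents.

\begin{proposition}\label{Prop:sharp}
Let $N\ge2$, $p>1$, $q>0$ and $1<s<2$. There are an equation
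\eqref{Eq:main}--\eqref{Eq:structure}, an open set $\Omega$, and a solution
satisfying {\bf (B1)}, whose boundary measure is non-zero and vanishes on every
set of Hausdorff dimension less than $N-1+s$.
\end{proposition}

\begin{remark}
If $u$, $\A$ and $\Omega$ do not depend on $t$, then $\mu=\mu_o\otimes dt$.
Almost every time slice of $S$ then carries $\mu_o$ and has zero $\HH^{N-\eps}$
measure. Thus Theorem~\ref{Thm:main} contains its elliptic counterpart, and
Bourgain's theorem with it.
\end{remark}

\subsection{Novelty and Significance}
Harmonic measure has dimension at most $1$ in the plane \cite{JW}. In $\rr^N$,
$N\ge3$, its dimension can exceed $N-1$ \cite{Wolff}, but Bourgain \cite{Bo}
proved that it stays below $N$ by an amount independent of the domain. Explicit
values of this gap, and recently values independent of $N$, are given in
\cite{ABG,gap1,gap2}. There is no gap for the packing dimension \cite{GM}. For
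the elliptic $p$-laplacian with $p\ge N$ we refer to \cite{ALV}.

The closest parabolic result is due to Badger and Genschaw \cite{BG}. They
proved Bourgain's theorem for the heat equation, assuming that nearly every point
of the essential boundary is regular. In their introduction they state that they
expect the same for uniformly parabolic operators in divergence form, and leave
this open. Corollary~\ref{Cor:linear} settles the question, and needs no
regularity assumption.

For the parabolic $p$-laplacian with $p>2$, the measure \eqref{Eq:mu} was studied
by Avelin, Kuusi and Nystr\"om \cite{AKN}, who estimated it in NTA cylinders and
compared it with surface measure in $C^{1,1}$ cylinders; see also \cite{Av}. As
far as we know, no upper bound below $N+1$ for its dimension was available in
general open sets, even for the prototype $p$-laplacian and porous medium
equations. Theorem~\ref{Thm:main} covers all $p>1$ and $q>0$. This includes the
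sub-critical singular ranges, where the usual Harnack inequality fails. We do not
claim that \eqref{Eq:eps} is optimal; for the Laplacian it is much smaller than
the values just quoted.

From \cite{Bo} we take the idea of an alternative, repeated along a tree of
cubes, between small Hausdorff content and fast decay. Its implementation in
\cite{Bo,BG} rests on superposition, on the Markov property, and on one fixed
grid. None of these is available for \eqref{Eq:main}: the measure $\mu$ does not
represent solutions, and the shape of the natural cylinders changes with the size
of $u$.

We therefore state the alternative for $u$ instead of $\mu$. Extending $u$ by
zero, and reducing its supremum along nested intrinsic cylinders in which the
complement is thick, is the technique behind the Wiener-type estimates of
\cite{GL,GLL}. We apply it with no thickness hypothesis: in each cylinder, either
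the upper bound for $u$ drops by a large factor, or the zero set of $u$ has an
economical cover. The grid is changed whenever the bound drops. The main new
point is that a single weight, \eqref{Eq:weight} below, does not increase in
either case, and controls both $\mu$ and the Hausdorff content.

Section~\ref{S:prelim} collects energy estimates and introduces the grids.
Section~\ref{S:aux} contains three lemmas on the zero set of a sub-solution.
Theorem~\ref{Thm:main}, Corollary~\ref{Cor:linear} and
Proposition~\ref{Prop:sharp} are proved in Sections~\ref{S:proof},
\ref{S:linear} and \ref{S:sharp}.

\section{Preliminaries}\label{S:prelim}
The letter $\gamma$ denotes constants that depend only on $N$, $p$, $q$, and on
any parameter explicitly indicated. Suprema and oscillations are essential ones,
$(f)_P$ is the mean of $f$ over $P$, and $\A$ stands for $\A(x,t,u,Du)$.

A dilation of time multiplies $\A$ by a constant and preserves the null sets of
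$\HH^s$. Hence we assume from now on that $C_o=\kappa^{-p}$ and
$C_1=\kappa^{1-p}$. The estimates will use only the weaker bounds
\begin{equation}\label{Eq:norm}
\A\cdot Du\ge\tfrac12\kappa^{-p}|Du|^p,\qquad|\A|\le\kappa^{1-p}|Du|^{p-1}.
\end{equation}
The lemmas of this section are of a standard kind. We prove them because our
sub-solutions may jump in time, and because we need the dependence on $\kappa$.
The first one uses a convexity argument from \cite{AL}.

\begin{lemma}\label{Lm:chain}
Let $H:[0,\infty)\to[0,\infty)$ be continuous, piecewise affine and
non-decreasing, and set $\widehat H(s)=q\int_0^sH(y)y^{q-1}dy$. Assume either
that $u$ is a sub-solution in $G$, or that $u$ is a solution in $\Omega$
satisfying {\bf (B1)} or {\bf (B2)} and $H=0$ near the origin. Then, for all
non-negative $\eta\in C_o^1(G)$,
\begin{equation}\label{Eq:chain}
\iint\A\cdot D\big(H(u)\eta\big)\,dxdt\le\iint\widehat H(u)\eta_t\,dxdt .
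\end{equation}
\end{lemma}
\begin{proof}
Let $\vp=H(u)\eta$ and $\vp_h(x,t)=\frac1h\int_t^{t+h}\vp(x,s)\,ds$, with $h>0$
small. This function is non-negative and compactly supported in $G$, with
$\partial_t\vp_h\in L^\infty$ and $D\vp_h\in L^p$. Under {\bf (B1)} its support
is a compact subset of $\Omega$, and under {\bf (B2)} we have
$\vp\in L^p(t_1,t_2;W_o^{1,p}(E))$. In each case, approximation by smooth
functions shows that $\vp_h$ may be used as a test function. Therefore
\[
\iint\A\cdot D\vp_h\,dxdt\le\iint u^q\partial_t\vp_h\,dxdt
=\iint\frac{u^q(x,t-h)-u^q(x,t)}{h}H(u)\eta\,dxdt .
\]
Since $H$ is non-decreasing, $(y^q-s^q)H(s)\le\widehat H(y)-\widehat H(s)$ for
all $y,s\ge0$. Thus the last integral is at most
\[
\iint\widehat H(u)\frac{\eta(x,t+h)-\eta(x,t)}{h}\,dxdt ,
\]
and we let $h\to0$.
\end{proof}

For $k\ge0$ take $H(s)=(s-k)_+$, and write $g_k$ for $\widehat H$. Let
$\zeta\in C_o^\infty(G)$ with $0\le\zeta\le1$, and let $\eta$ be $\zeta^p$ times
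a non-increasing approximation of the characteristic function of $\{t<t_*\}$.
Then \eqref{Eq:norm}, \eqref{Eq:chain} and Young's inequality give
\begin{equation}\label{Eq:energy}
\begin{aligned}
\sup_t\int g_k(u)\zeta^p\,dx&+\kappa^{-p}\iint|D(u-k)_+|^p\zeta^p\,dxdt\\
&\le\gamma\iint\big[(u-k)_+^p|D\zeta|^p+g_k(u)|\zeta_t|\big]\,dxdt .
\end{aligned}
\end{equation}
For $q=1$ and cylindrical domains, the next fact is in \cite[Lemma~2.1]{GLL}.

\begin{lemma}\label{Lm:ext}
If a solution $u$ in $\Omega$ satisfies {\bf (B1)} or {\bf (B2)}, then its
extension by zero is a sub-solution in $G$.
\end{lemma}
\begin{proof}
The extension is locally bounded in $G$, and \eqref{Eq:energy} holds for all
$k>0$. Letting $k\to0$ shows that $u\in V(G)$. Next use \eqref{Eq:chain} with
$H(s)=\min\{(s-k)_+/k,1\}$, and discard the non-negative term
$\eta H'(u)\A\cdot Du$. As $k\to0$ we have $\widehat H(u)\to u^q$. Moreover
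$H(u)\A\to\A$, because $Du=0$, and hence $\A=0$, a.e.\ in $\{u=0\}$. We obtain
$\langle\mu,\eta\rangle\ge0$.
\end{proof}

From here to the end of Section~\ref{S:proof}, $u$ is a sub-solution in $G$.

For $i,l\in\mathbb Z$, let $\DD(i,l)$ be the partition of $\rr^{N+1}$ into the
cylinders $R=K\times I$, where $K$ is a half-open dyadic cube of edge $r_R$ and
$I$ is a half-open dyadic interval of length $\tau_R$, with
\[
r_R=2^{-i},\qquad\tau_R=2^{-\lceil pi+(q+1-p)l\rceil}.
\]
A cylinder is always considered together with its indices $(i,l)$, and we attach
to it the numbers
\[
M_R=2^{-l},\qquad\Lambda_R=M_R^{p-1}r_R^{-p}.
\]
These cylinders are intrinsic for the level $M_R$, in the sense that
\begin{equation}\label{Eq:intrinsic}
\tfrac12M_R^{q+1-p}r_R^p<\tau_R\le M_R^{q+1-p}r_R^p .
\end{equation}
For $\theta>0$, let $\theta R$ be the open cylinder with the same center as $R$
and with all edges, the temporal one included, multiplied by $\theta$. We call
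$R$ {\it admissible} if
\[
2R\subset G\qquad\text{and}\qquad u\le M_R\ \text{ a.e.\ in }2R .
\]
Every point of $G$ lies in an admissible cylinder: choose first $l$, using the
local boundedness of $u$, and then $i$ large.

Let $(x_R,t_R)$ be the lowest corner of $R$. By {\it normalizing} $R$ we mean
replacing $u$ and $\A$ by
\[
M_R^{-1}u(x_R+r_Rx,t_R+\tau_Rt)\quad\text{and}\quad
\tau_RM_R^{-q}r_R^{-1}\A(x_R+r_Rx,t_R+\tau_Rt).
\]
Then $R$ becomes $[0,1)^{N+1}$, and the $\mu$-measure of each set is divided by
$M_R^qr_R^N$. By \eqref{Eq:intrinsic}, the new function is a sub-solution for
which \eqref{Eq:norm} holds.

\begin{lemma}\label{Lm:mass}
Let $2R\subset G$ and $u\le\Theta M_R$ in $2R$, where $\Theta\ge1$. After
normalizing $R$,
\[
\iint_R|Du|^p\,dxdt+\mu(R)\le\gamma(\Theta)\kappa^p .
\]
In particular, in the original variables, every admissible cylinder satisfies
\begin{equation}\label{Eq:mass}
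\mu(R)\le\gamma\kappa^p\Lambda_R|R| .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{Eq:energy} with $k=0$, the integral of $|Du|^p$ over $\frac32R$ is at
most $\gamma(\Theta)\kappa^p$. To bound $\mu(R)$, insert in \eqref{Eq:mu} a
cutoff function supported in $\frac32R$ and equal to $1$ on $R$. Finally,
$M_R^qr_R^N\le2\Lambda_R|R|$ by \eqref{Eq:intrinsic}.
\end{proof}

We also need a lemma of De Giorgi type.

\begin{lemma}\label{Lm:DG}
For every $\lambda\in(0,1)$ there is $\nu_o\in(0,1)$, depending only on $N$, $p$,
$q$, $\lambda$, such that for every admissible $R$
\[
(u^q)_R\le\nu_o\kappa^{-N}M_R^q\quad\Longrightarrow\quad
u\le\lambda M_R\ \text{ a.e.\ in }\tfrac34R .
\]
\end{lemma}
\begin{proof}
Normalize $R$, and let constants depend on $\lambda$. For $n\ge0$ set
\[
k_n=\lambda(1-2^{-n-1}),\qquad R_n=(\tfrac34+2^{-n-2})R,\qquad
Y_n=|\{u>k_n\}\cap R_n| .
\]
Take cutoff functions $\zeta_n\in C_o^\infty(R_n)$, equal to $1$ in $R_{n+1}$,
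with first derivatives bounded by $\gamma2^n$. Since $k_n\ge\lambda/2$ and
$u\le1$, the function $g_{k_n}(u)$ is comparable to $(u-k_n)_+^2$. By
\eqref{Eq:energy}, $v=(u-k_n)_+\zeta_n^p$ satisfies
\[
\sup_t\int v^2\,dx\le\gamma2^{pn}Y_n,\qquad
\iint|Dv|^p\,dxdt\le\gamma\kappa^p2^{pn}Y_n .
\]
We use the embedding \cite[Chapter~I, Proposition~3.1]{DB}
\[
\iint v^{p\frac{N+2}{N}}dxdt\le
\gamma\iint|Dv|^p\,dxdt\,\Big(\sup_t\int v^2\,dx\Big)^{\frac pN}.
\]
As $v\ge\lambda2^{-n-2}$ in $\{u>k_{n+1}\}\cap R_{n+1}$, it gives
$Y_{n+1}\le\kappa^p\gamma^{n+1}Y_n^{1+p/N}$. By
\cite[Chapter~I, Lemma~4.1]{DB}, $Y_n\to0$ if $Y_0\le\gamma^{-1}\kappa^{-N}$ for
a suitable $\gamma$. Since $Y_0\le(2/\lambda)^q(u^q)_R$, this holds for $\nu_o$
small.
\end{proof}

Finally, let $\HH^s_\infty$ denote the Hausdorff content. If $P$ is the product
of a dyadic cube and a dyadic interval, and $d$ is its shortest edge, then $P$ is
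a union of $|P|d^{-N-1}$ cubes of edge $d$. Hence
\begin{equation}\label{Eq:content}
\HH_\infty^{N+1-\eps}(P)\le\gamma|P|\,d^{-\eps}\qquad\text{for }0<\eps<1 .
\end{equation}
We shall combine this with the elementary implication
\begin{equation}\label{Eq:BC}
\sum_k\HH^s_\infty(X_k)<\infty\quad\Longrightarrow\quad
\HH^s\Big(\limsup_{k\to\infty}X_k\Big)=0 .
\end{equation}

\section{Auxiliary Lemmas}\label{S:aux}
Let $R_{i,l}(z)$ be the cylinder of $\DD(i,l)$ that contains $z$. The {\it zero
set} of $u$ is the Borel set
\[
Z=Z(u)=\Big\{z\in G:\ \lim_{i\to\infty}(u^q)_{R_{i,l}(z)}=0\
\text{ for every }l\in\mathbb Z\Big\}.
\]
Given $R\in\DD(i,l)$ and $k\ge0$, the cylinders of $\DD(i+k,l)$ contained in $R$
are its {\it descendants of generation $k$}. They form nested partitions of $R$,
and we write $P_k(z)$ for the one that contains $z$. If $P$ is a descendant of
$R$, then $2P\subset2R$ and $M_P=M_R$; so $P$ is admissible whenever $R$ is. Set
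\[
\alpha=\tfrac14\min\{1,q,p-1\}.
\]

The first lemma says that, outside a small exceptional set, the means of $u^q$
around points of $Z$ decay at a definite rate. The time oscillation is handled
through weighted means, as in \cite{GS}, and the rest is the classical chaining
argument for Lebesgue points.

\begin{lemma}\label{Lm:trace}
Let $2R\subset G$ and $u\le\Theta M_R$ in $2R$, where $\Theta\ge1$. For each
$k\ge0$ there is a family $\BB_k$ of descendants of $R$ of generation $k$ such
that, with $\gamma_1=\gamma(\Theta)\kappa^p$,
\begin{equation}\label{Eq:bad}
\sum_{P\in\BB_k}|P|\le\gamma_12^{-2\alpha k}|R| ,
\end{equation}
and
\begin{equation}\label{Eq:good}
(u^q)_{P_k(z)}\le\gamma_12^{-2\alpha k}M_R^q
\end{equation}
whenever $z\in Z\cap R$ and $P_n(z)\notin\BB_n$ for all $n\ge k$.
\end{lemma}
\begin{proof}
Normalize $R$, write $w=u^q$, and let constants depend on $\Theta$. A descendant
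$P=K\times I$ of generation $k$ now has spatial edge $s=2^{-k}$, and
$\frac12s^p\le|I|\le2s^p$. Define
\[
e(P)=\frac1{|P|}\Big(\iint_P(1+|Du|^p)\,dxdt+\mu(P)\Big)\ge1 .
\]
We claim that
\begin{equation}\label{Eq:poincare}
\big(|w-(w)_P|\big)_P\le\gamma s^{4\alpha}e(P).
\end{equation}
Take a smooth $\psi\ge0$, compactly supported in the interior of $K$, with
$\int\psi\,dx=1$ and $\psi+s|D\psi|\le\gamma s^{-N}$. Put
$\bar w(t)=\int w(x,t)\psi(x)\,dx$ and $q_1=\min\{q,1\}$. The function
$y\mapsto y^q$ is H\"older continuous on $[0,\Theta]$ with exponent $q_1$.
Therefore the inequalities of Jensen and Poincar\'e give, for a.e.\ $t\in I$,
\begin{align*}
\frac1{|K|}\int_K|w(x,t)-\bar w(t)|\,dx
&\le\frac{\gamma}{|K|^2}\int_K\int_K|u(x,t)-u(y,t)|^{q_1}\,dxdy\\
&\le\gamma\Big(\frac s{|K|}\int_K|Du(x,t)|\,dx\Big)^{q_1}.
\end{align*}
Averaging over $I$, we find
\[
(|w-\bar w|)_P\le\gamma\big(s\,e(P)\big)^{q_1}\le\gamma s^{q_1}e(P).
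\]
Next insert $\vp=\psi(x)\chi(t)$ in \eqref{Eq:mu}, with $\chi$ smooth and
supported in the interior of $I$. It follows that the distributional derivative
of $\bar w$ is a finite measure there, and that
\[
\osc_I\bar w\le\iint_P|\A||D\psi|\,dxdt+\int_P\psi\,d\mu
\le\gamma s^{-N-1}|P|\,e(P)\le\gamma s^{p-1}e(P).
\]
The last two estimates prove \eqref{Eq:poincare}.

Let $\BB_k$ consist of the descendants of generation $k$ with
$e(P)>2^{2\alpha k}$. These are disjoint, so \eqref{Eq:bad} follows from
Lemma~\ref{Lm:mass}.

Now let $z$ be as in the statement. Since $|P_n(z)|\le\gamma|P_{n+1}(z)|$,
\eqref{Eq:poincare} yields
\[
\big|(w)_{P_n(z)}-(w)_{P_{n+1}(z)}\big|\le\gamma2^{-4\alpha n}e(P_n(z))
\le\gamma2^{-2\alpha n}\qquad\text{for }n\ge k .
\]
As $z\in Z$, we have $(w)_{P_n(z)}\to0$. Summing over $n\ge k$ gives
\eqref{Eq:good}.
\end{proof}

It follows that the zero set has an economical cover wherever $u$ is not small
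on average.

\begin{lemma}\label{Lm:cover}
For every $\nu\in(0,1)$ there is $\delta\in(0,1)$, depending only on $N$, $p$,
$q$, $\kappa$, $\nu$, with
\begin{equation}\label{Eq:delta}
\delta\ge\frac{\nu}{\gamma\log(2\kappa/\nu)},
\end{equation}
and with the following property. If $R$ is admissible and $(u^q)_R>\nu M_R^q$,
then $Z\cap R$ is covered by a countable family $\mathcal C$ of descendants of
$R$, of generations at least $1$, such that
\begin{equation}\label{Eq:cover}
\sum_{P\in\mathcal C}|P|\Big(\frac{r_R}{r_P}\Big)^\delta\le|R| .
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{Lm:trace} with $\Theta=1$. Let $k_o$ be the least positive
integer such that
\[
\gamma_1\sum_{k\ge k_o}2^{-\alpha k}\le\frac\nu4 ,
\]
and set $\delta=\min\{\alpha,\nu/(4k_o)\}$. Then
$k_o\le\gamma\log(2\kappa/\nu)$, which gives \eqref{Eq:delta}. Moreover
$2^{\delta k_o}\le2^{\nu/4}\le1+\frac\nu4$.

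Let $\mathcal L$ be the family of the descendants $P$ of generation $k_o$ with
$(u^q)_P\le\frac\nu2M_R^q$. Since $u\le M_R$ and $(u^q)_R>\nu M_R^q$, the other
descendants of that generation have total measure at least $\frac\nu2|R|$. Define
\[
\mathcal C=\mathcal L\cup\bigcup_{k\ge k_o}\BB_k .
\]
If $z\in Z\cap R$ lies in no cylinder of $\bigcup_{k\ge k_o}\BB_k$, then
$P_{k_o}(z)\in\mathcal L$ by \eqref{Eq:good}. Thus $\mathcal C$ covers $Z\cap R$.
By \eqref{Eq:bad},
\begin{align*}
\frac1{|R|}\sum_{P\in\mathcal C}|P|\Big(\frac{r_R}{r_P}\Big)^\delta
&\le\Big(1-\frac\nu2\Big)2^{\delta k_o}
+\gamma_1\sum_{k\ge k_o}2^{(\delta-2\alpha)k}\\
&\le\Big(1-\frac\nu2\Big)\Big(1+\frac\nu4\Big)+\frac\nu4\le1 .\qedhere
\end{align*}
\end{proof}

The last lemma shows that $Z$ contains all of $\Sigma$, except for a set of lower
dimension.

\begin{lemma}\label{Lm:boundary}
If a solution $u$ in $\Omega$ vanishes on $\Sigma$, then
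$\HH^{N+1-\alpha/p}(\Sigma\setminus Z)=0$.
\end{lemma}
\begin{proof}
Under {\bf (B1)} we have $\Sigma\subset Z$. In the other two cases, fix $l$ and a
cylinder $R=K\times I\in\DD(i,l)$ with $\overline{2R}\subset G$. For each $l$,
countably many such cylinders cover $G$. It is therefore enough to show that
\begin{equation}\label{Eq:goal}
(u^q)_{P_k(z)}\to0\quad\text{for }\HH^{N+1-\alpha/p}\text{-a.e.\ }
z\in\Sigma\cap R .
\end{equation}
In this proof $C$ denotes constants that are independent of $k$, $n$ and $m$.

Assume {\bf (B3)}. There is $\Theta$ such that $u_m\le\Theta M_R$ in $2R$ for all
$m$. Given $k$, choose $m$ such that $|(u_m^q)_P-(u^q)_P|\le2^{-k}$ for each of
the finitely many descendants $P$ of generation $k$. Apply Lemma~\ref{Lm:trace}
to this $u_m$, and let $X_k$ be the union of all the cylinders in the families
$\BB_n$, $n\ge k$. The shortest edge of a descendant of generation $n$ is at
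least $C^{-1}2^{-pn}$. Hence \eqref{Eq:content} and \eqref{Eq:bad} give
\begin{equation}\label{Eq:Xk}
\HH_\infty^{N+1-\alpha/p}(X_k)\le C\sum_{n\ge k}2^{-2\alpha n}2^{\alpha n}
\le C2^{-\alpha k}.
\end{equation}
Since $\Sigma\subset Z(u_m)$, \eqref{Eq:good} shows that
$(u^q)_{P_k(z)}\le2^{-k}+C2^{-2\alpha k}$ for
$z\in(\Sigma\cap R)\setminus X_k$. Now \eqref{Eq:goal} follows from
\eqref{Eq:BC}.

Assume {\bf (B2)}. We recall that if $v\in W_o^{1,p}(E)$ is extended by zero,
then the mean of $|v|$ over the ball $B_\rho(x)$ tends to $0$ with $\rho$ for all
$x\notin E$, except for a set of zero $p$-capacity, and hence of zero
$\HH^{N-1}$ measure \cite[\S5.1, Theorems~6.2.1 and 9.1.3]{AH}. Fix
$\psi\in C_o^\infty(O)$ equal to $1$ near $\overline K$. Apply this fact to the
countably many functions
\[
v_J=\frac1{|J|}\int_J\psi u(\cdot,t)\,dt,\qquad J\subset I\ \text{ dyadic},
\]
and let $E_o$ be the union of their exceptional sets. Then
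$\HH^N(E_o\times I)=0$.

Write $P_k(z)=K_k(x)\times I_k(t)$. If $z=(x,t)\in\Sigma\cap R$ and
$x\notin E_o$, a telescoping sum of the means of $v_{I_k(t)}$ over the cubes
$K_n(x)$, together with Poincar\'e's inequality, gives
\[
(u)_{P_k(z)}\le C\sum_{n\ge k}2^{-n}\big(|Du|\big)_{K_n(x)\times I_k(t)} .
\]
Let $X_k$ now be the union of those sets $K_n(x)\times I_k(t)\subset R$,
$n\ge k$, on which the mean of $|Du|$ exceeds $2^{2\alpha n}$. For each $n$ these
sets have total measure at most $C2^{-2\alpha n}$, and shortest edge at least
$C^{-1}2^{-pn}$. Thus \eqref{Eq:Xk} holds again. If in addition $z\notin X_k$,
then $(u)_{P_k(z)}\le C2^{-k/2}$, because $2\alpha\le\frac12$. As $u$ is bounded
in $R$, we have $(u^q)_P\le C(u)_P^{\min\{q,1\}}$, and \eqref{Eq:goal} follows
from \eqref{Eq:BC}.
\end{proof}

\section{Proof of Theorem~\ref{Thm:main}}\label{S:proof}
We begin by fixing the parameters. Choose integers $a\ge2$ and $b\ge1$, depending
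only on $N$, $p$, $q$, such that
\begin{equation}\label{Eq:ab}
pa+(q+1-p)b\ge2,\qquad(p-1)b-pa\ge1+2^{N+2}(p+1).
\end{equation}
To do so, take a fraction $a/b$ with
\[
\frac{\max\{0,p-1-q\}}p<\frac ab<\frac{p-1}p ,
\]
which is possible because $p>1$ and $q>0$, and multiply $a$ and $b$ by a large
integer. The first condition in \eqref{Eq:ab} makes $\DD(i+a,l+b)$ a refinement
of $\DD(i,l)$. The second one makes $\Lambda$ much smaller on the finer grid.

Let $\nu_o$ be given by Lemma~\ref{Lm:DG} with $\lambda=2^{-b}$, set
$\nu=\nu_o\kappa^{-N}$, and take $\delta$ from Lemma~\ref{Lm:cover}. The function
\[
f(\sigma)=2^{-N-1}\,2^{-2^{N+2}(p+1)\sigma}+(1-2^{-N-1})\,2^{2(p+1)\sigma}
\]
satisfies $f(0)=1$ and $f'(0)=-2^{-N}(p+1)\log2<0$. Hence $f\le1$ on an interval
$[0,\sigma_o]$, with $\sigma_o=\sigma_o(N,p)>0$. We set
\[
\sigma=\min\Big\{\sigma_o,\frac\delta{p+1}\Big\}\in(0,1),
\]
and define the {\it weight} of a cylinder by
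\begin{equation}\label{Eq:weight}
W(R)=|R|\,\big(\Lambda_R\,r_R^{-1/a}\big)^\sigma .
\end{equation}

\subsection{The First Step}
Let $R\in\DD(i,l)$ be admissible. We construct a countable family
$\mathcal C(R)$ of admissible cylinders, which covers $Z\cap R$ and satisfies
\begin{equation}\label{Eq:step}
\sum_{P\in\mathcal C(R)}W(P)\le W(R),
\end{equation}
as well as
\begin{equation}\label{Eq:shape}
r_P\le\frac{r_R}2,\qquad
\Big(\frac{r_P}{r_R}\Big)^{\frac ba}\le\frac{M_P}{M_R}\le1
\qquad\text{for all }P\in\mathcal C(R).
\end{equation}

Suppose first that $(u^q)_R>\nu M_R^q$. Let $\mathcal C(R)$ be the family of
Lemma~\ref{Lm:cover}. Its members are admissible and have $M_P=M_R$, so
\eqref{Eq:shape} holds. Moreover
\[
\frac{W(P)}{W(R)}=\frac{|P|}{|R|}\Big(\frac{r_R}{r_P}\Big)^{(p+\frac1a)\sigma}
\le\frac{|P|}{|R|}\Big(\frac{r_R}{r_P}\Big)^{\delta},
\]
and \eqref{Eq:step} follows from \eqref{Eq:cover}.

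Suppose now that $(u^q)_R\le\nu M_R^q$. By Lemma~\ref{Lm:DG},
\begin{equation}\label{Eq:drop}
u\le2^{-b}M_R\quad\text{a.e.\ in }\tfrac34R .
\end{equation}
Cut every edge of $R$ into four equal parts. This divides $R$ into $4^{N+1}$
pieces. Let $R'$ be the union of the $2^{N+1}$ central ones, so that
$|R'|=2^{-N-1}|R|$. Each piece is a union of cylinders of $\DD(i+2,l)$, since
$2p>2$. It is also a union of cylinders of $\DD(i+a,l+b)$, by $a\ge2$ and the
first condition in \eqref{Eq:ab}. Therefore
\[
\mathcal C(R)=\{P\in\DD(i+a,l+b):P\subset R'\}\cup
\{P\in\DD(i+2,l):P\subset R\setminus R'\}
\]
is a partition of $R$, and it satisfies \eqref{Eq:shape}.

A cylinder of the first kind has $2P\subset\frac34R$ and $M_P=2^{-b}M_R$, so it
is admissible by \eqref{Eq:drop}. By the second condition in \eqref{Eq:ab},
\[
\frac{W(P)}{W(R)}=\frac{|P|}{|R|}\,2^{[pa+1-(p-1)b]\sigma}
\le\frac{|P|}{|R|}\,2^{-2^{N+2}(p+1)\sigma}.
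\]
A cylinder of the second kind is a descendant of $R$, hence admissible, and
\[
\frac{W(P)}{W(R)}=\frac{|P|}{|R|}\,2^{2(p+\frac1a)\sigma}
\le\frac{|P|}{|R|}\,2^{2(p+1)\sigma}.
\]
Adding up, the left-hand side of \eqref{Eq:step} is at most
$f(\sigma)W(R)\le W(R)$.

\subsection{The Induction}
Fix an admissible cylinder $R_o$. From now on $C$ denotes constants that may
depend on $R_o$ and $\kappa$, but not on $m$ or $P$. Define
\[
\mathcal F_0=\{R_o\},\qquad
\mathcal F_{m+1}=\bigcup_{R\in\mathcal F_m}\mathcal C(R).
\]
By induction, each $\mathcal F_m$ is a countable family of admissible cylinders
that covers $Z\cap R_o$, and
\begin{equation}\label{Eq:sum}
\sum_{P\in\mathcal F_m}W(P)\le W(R_o).
\end{equation}
Iterating \eqref{Eq:shape}, we see that every $P\in\mathcal F_m$ satisfies
\[
r_P\le2^{-m}r_{R_o},\qquad C^{-1}r_P^{b/a}\le M_P\le M_{R_o}.
\]
Set $\vartheta=p+qb/a>1$. By \eqref{Eq:intrinsic},
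$\tau_P\ge\frac12M_{R_o}^{1-p}M_P^qr_P^p\ge C^{-1}r_P^\vartheta$. Thus the
shortest edge of $P$ is at least $C^{-1}r_P^\vartheta$. Let
\[
\eps_1=\min\Big\{\frac\sigma{2a\vartheta},\frac\alpha p\Big\}.
\]

We split $\mathcal F_m$ according to the size of $\Lambda_P$. If
$\Lambda_P\ge1$, then by \eqref{Eq:content}
\[
\HH_\infty^{N+1-\eps_1}(P)\le C|P|\,r_P^{-\frac\sigma{2a}}
\le C\,W(P)\,r_P^{\frac\sigma{2a}}.
\]
If $\Lambda_P<1$, then $\Lambda_P\le\Lambda_P^\sigma$, and by \eqref{Eq:mass}
\[
\mu(P)\le C\Lambda_P^\sigma|P|=C\,W(P)\,r_P^{\frac\sigma a}.
\]
Let $S_m$ be the union of the cylinders of the first type, and $S'_m$ the union
of those of the second type. By \eqref{Eq:sum},
\[
Z\cap R_o\subset S_m\cup S'_m,\qquad
\HH_\infty^{N+1-\eps_1}(S_m)+\mu(S'_m)\le C2^{-\frac{m\sigma}{2a}} .
\]
By \eqref{Eq:BC}, the Borel set $S(R_o)=\limsup S_m$ has zero $\HH^{N+1-\eps_1}$
measure. Every point of $(Z\cap R_o)\setminus S(R_o)$ lies in $S'_m$ for all
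large $m$, and therefore
\[
\mu\big((Z\cap R_o)\setminus S(R_o)\big)=0 .
\]

Let $S_*$ be the union of the sets $S(R_o)$ over the countably many admissible
cylinders. Since these cover $G$, we have $\mu(Z\setminus S_*)=0$. As $\mu$ is
supported in $\Sigma$, it is carried by
\[
S=(\Sigma\cap S_*)\cup(\Sigma\setminus Z),
\]
and $\HH^{N+1-\eps_1}(S)=0$ by Lemma~\ref{Lm:boundary}.

Finally, $a$, $b$, $\vartheta$, $\alpha$, $\sigma_o$ and $\nu_o$ depend only on
$N$, $p$, $q$. Hence \eqref{Eq:delta}, with $\nu=\nu_o\kappa^{-N}$, gives
$\eps_1\ge c\,\kappa^{-N}/\log(2\kappa)$ for a suitable $c=c(N,p,q)$.
\qed

\section{Proof of Corollary~\ref{Cor:linear}}\label{S:linear}
We use the following classical facts. The first two belong to the Perron--Wiener
method (see \cite{CC} for the general theory); the pole $z_o$ is kept fixed.
\begin{itemize}
\item[(i)] If $v\in C(\overline\Omega)$ and $Lv\ge0$ weakly in $\Omega$, then
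$\int v\,d\omega_\Omega\le v(z_o)$. In particular, equality holds if $Lv=0$ in
$\Omega$.
\item[(ii)] If the open sets $\Omega_m\ni z_o$ increase to $\Omega$ and
$\overline{\Omega}_m\subset\Omega$, then $\omega_{\Omega_m}\to\omega_\Omega$
weakly.
\item[(iii)] $L$ has a fundamental solution $\Gamma(z,z')\ge0$ with a Gaussian
upper bound \cite{Ar}. If $\phi$ is bounded, measurable and compactly supported,
then $\Gamma\phi=\int\Gamma(\cdot,z')\phi(z')\,dz'$ is continuous and
$L\Gamma\phi=\phi$ weakly. If $\omega\ge0$ is a finite, compactly supported
measure, then $h=\Gamma^*\omega=\int\Gamma(z,\cdot)\,d\omega(z)$ and $Dh$ are
locally integrable,
\[
L^*h=-\partial_th-\dvg(\mathbf a^TDh)=\omega ,
\]
and $D\min\{h,k\}\in L^2_{\rm loc}$ for every $k>0$.
\end{itemize}
The last property is obtained by mollifying $\omega$ and using the energy
estimate for $(k-h)_+$.

Let $g=\Gamma(z_o,\cdot)-\Gamma^*\omega_\Omega$. For $\phi$ as in (iii),
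\begin{equation}\label{Eq:green}
\iint g\phi\,dxdt=\Gamma\phi(z_o)-\int\Gamma\phi\,d\omega_\Omega .
\end{equation}
By (i), the right-hand side is non-negative if $\phi\ge0$, and is zero if
$\phi=0$ in $\Omega$. Thus, after a change on a null set,
\[
0\le g\le\Gamma(z_o,\cdot),\qquad g=0\ \text{ outside }\Omega .
\]
In particular, both terms in the definition of $g$ are locally bounded in
$G=\rr^{N+1}\setminus\{z_o\}$. By (iii), $g\in V(G)$ and $L^*g=-\omega_\Omega$ in
$G$. After reversing time, $g$ is a sub-solution in $G$, and a solution in
$\Omega\setminus\{z_o\}$, of an equation
\eqref{Eq:main}--\eqref{Eq:structure} with $p=2$ and $q=1$. Its measure
\eqref{Eq:mu} is $\omega_\Omega$.

The same construction in the sets $\Omega_m$ of (ii) gives sub-solutions
$g_m\le\Gamma(z_o,\cdot)$, each of which is zero in a neighborhood of
$\partial\Omega$. By (ii) and \eqref{Eq:green}, $g_m\to g$ weakly in
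$L^1_{\rm loc}$. Hence $g$ satisfies {\bf (B3)}, and Theorem~\ref{Thm:main}
gives the first assertion.

For the second one, a cube of edge $d\le1$ is covered by at most $2/d$ sets of
parabolic diameter at most $\gamma d$. So every $\HH^{N+1-\eps}$-null set is null
for the parabolic Hausdorff measure of dimension $N+2-\eps$.
\qed

\section{Proof of Proposition~\ref{Prop:sharp}}\label{S:sharp}
For linear equations such examples are due to Sweezy \cite{Sw1,Sw2}. We adapt the
method, a quasiconformal change of variables, to every $p$. The sign $\simeq$
denotes comparability, with constants that depend on $s$ and $p$.

Take a von Koch curve $\Psi_o:\rr\to\rr^2$ with
$|\Psi_o(y)-\Psi_o(y')|\simeq|y-y'|^{1/s}$, and let $E$ be the quasidisk on its
left. Compose a Riemann map of the upper half-plane onto $E$ with the
Beurling--Ahlfors extension of the boundary correspondence
\cite[Chapter~IV]{Ah}. This extends $\Psi_o$ to a quasisymmetric homeomorphism
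$\Psi$ of $\{y_2\ge0\}$ onto $\overline E$. In the interior, $\Psi$ is an
orientation-preserving $C^1$ diffeomorphism, bi-Lipschitz for the hyperbolic
metrics. By Koebe's theorem and quasisymmetry,
\[
|D\Psi(y)\xi|\simeq\frac{\operatorname{dist}(\Psi(y),\partial E)}{y_2}|\xi|
\simeq y_2^{\frac1s-1}|\xi| .
\]
Write $\Psi^{-1}=(\phi_1,\phi_2)$, and define in $E$
\[
u=\phi_2^\beta,\qquad\F=(-\partial_2\phi_1,\partial_1\phi_1),\qquad
\text{where }\ \Big(\beta-\frac1s\Big)(p-1)=1-\frac1s .
\]
Then $u$ tends to zero on $\partial E$, $\dvg\F=0$ in $E$, and
\[
|\F|\simeq\phi_2^{1-\frac1s}\simeq|Du|^{p-1},\qquad
\F\cdot Du=\beta\phi_2^{\beta-1}\det D\Psi^{-1}\simeq|\F||Du| .
\]
For $x\in E$, let $\mathbf B(x)$ be the positive multiple of a rotation that maps
$|Du|^{p-2}Du$ to $\F$. By the last display, $\mathbf B$ is bounded and uniformly
elliptic. Extend it as the identity outside $E$ and in the remaining $N-2$
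directions. Then $\A=|\xi|^{p-2}\mathbf B(x)\xi$ satisfies
\eqref{Eq:structure}. For every $q$, the function $u$ is a stationary solution in
$\Omega=E\times\rr^{N-2}\times\rr$, and {\bf (B1)} holds with $G=\rr^{N+1}$.

For $\vp\in C_o^\infty(\rr^2)$ we have $\F\cdot D\vp=\det D(\phi_1,\vp)$.
Changing variables,
\[
-\int_E\F\cdot D\vp\,dx=-\int_{\{y_2>0\}}\partial_{y_2}(\vp\circ\Psi)\,dy
=\int_\rr\vp(\Psi_o(y_1))\,dy_1 .
\]
So $\mu$ is the product of the image of $dy_1$ under $\Psi_o$ with Lebesgue
measure in the other $N-1$ variables. It gives mass at most $C\rho^{N-1+s}$ to
every ball of radius $\rho$, and therefore vanishes on all sets of dimension less
than $N-1+s$.
\qed

\end{document}
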